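\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\bfM}{\mathbf M}
\newcommand{\hG}{\hat\Gamma}
\newcommand{\Dis}{\operatorname{Dis}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\operatorname{Id}}

\title[A Priori Bounds Beyond Bounded Type]{A Priori Bounds for H\'enon-like Renormalization Beyond Bounded Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

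\begin{document}

\begin{abstract}
We prove \emph{a priori} bounds for regular H\'enon-like renormalizations whose periods are eventually allowed to grow as fast as $R_{n+1}\leq cR_n^2$. The map need only be $C^{2+\alpha}$, and the bound at deep levels is an absolute constant. This extends the theorem of Crovisier, Lyubich, Pujals and Yang for $C^6$-maps of bounded type. The growth condition is optimal up to the value of $c$: we construct infinitely regularly renormalizable quadratic H\'enon maps with $R_{n+1}=O(R_n^2)$ and unbounded distortion. Thus, unlike in dimension one, real a priori bounds do not hold for all combinatorics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The renormalizations of a smooth unimodal map with a quadratic critical point are compositions of a quadratic map with a diffeomorphism of bounded distortion. These real \emph{a priori} bounds (\cite{Gu}, \cite{Su}, \cite[Chapter VI]{MS}) hold for all combinatorics and require little smoothness. They are also \emph{beau} in Sullivan's sense: at deep levels, the bound does not depend on the map.

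In dimension two, renormalization of strongly dissipative H\'enon-like maps was studied by perturbative methods, for period doubling in \cite{CLM} and for stationary combinatorics in \cite{Ha}. Crovisier, Lyubich, Pujals and Yang replaced strong dissipation with a Pesin-type regularity condition on the return maps \cite{CLPY1}. In \cite{CLPY2} they proved a priori bounds for regularly renormalizable $C^6$-maps of bounded type, with a constant depending on the map. Yang \cite{Y} deduced convergence of renormalization, again for bounded type.

It is natural to ask whether the assumption of bounded type can be dropped, as it can in dimension one. We show that it can be greatly relaxed but not dropped, and we locate the threshold up to a multiplicative constant.

\subsection{Statement of the Main Theorems}

We use the framework of \cite{CLPY2}, which is recalled in Section \ref{sec.defn}. A H\'enon-like map $F(x,y)=(f(x,y),x)$ on a rectangle $B$ has $N\leq\infty$ \emph{nested H\'enon-like returns} if there are periodic domains
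$$
B=\cB^0\Supset\cB^1\Supset\ldots \quad\text{of periods}\quad 1=R_0<R_1<\ldots
$$
such that $F^{R_n}|_{\cB^n}$ is H\'enon-like in a suitable chart for each $n\leq N$. Put $r_n:=R_{n+1}/R_n$. Roughly, a return is \emph{$(L,\epsilon,\lambda)$-regular} if its vertical direction contracts at rate $\lambda^{1\pm\epsilon}$ while its horizontal direction is nearly neutral. It is \emph{$\kappa$-quadratic} if its fold is non-degenerate with constant $\kappa$.

The \emph{distortion} $\Dis(G,\gamma)$ of a map $G$ along a curve $\gamma$ is the ratio of the largest to the smallest value of $\|DG(w)\|$ over unit vectors $w$ tangent to $\gamma$. Let $\bfM\geq2$ be an upper bound for
\begin{equation}\label{eq.data}
L,\quad \kappa^{-1},\quad (1-\lambda)^{-1},\quad \operatorname{diam}B,\quad \|DF\|_{C^{1+\alpha}},\quad \|D\log\Jac F\|_{C^0}.
\end{equation}

\begin{thma}
There is an absolute constant $K_0$, and for each $\alpha\in(0,1]$ there are $\epsilon_0,c_0>0$, with the following property. Let $F$ be a $C^{2+\alpha}$-H\'enon-like map with $N\leq\infty$ nested $(L,\epsilon,\lambda)$-regular, $\kappa$-quadratic returns, where $\epsilon\leq\epsilon_0$. There exist $\bar R$ and $K$, depending only on $\alpha,\epsilon,\lambda,\bfM$, such that if
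\begin{equation}\label{eq.growth}
r_n\leq\begin{cases}\epsilon_0/\epsilon&\text{when }R_n<\bar R,\\ c_0|\log\lambda|\,R_n&\text{when }R_n\geq\bar R,\end{cases}
\end{equation}
then for every $1\leq n\leq N$ and every horizontal segment $\gamma^n\subset\cB^n$,
$$
\Dis(F^{R_n},\gamma^n)\leq K.
$$
If moreover $R_n\geq\bar R$, then $\Dis(F^{R_n},\gamma^n)\leq K_0$.
\end{thma}

\begin{rem}
We choose $\bar R$ so large that \eqref{eq.growth} holds whenever all $r_n\leq\mathbf b$ and $\mathbf b\epsilon\leq\epsilon_0$. This is the case of bounded type. The proof in \cite[Section 6]{CLPY2} likewise takes $\epsilon$ small in terms of $\mathbf b$, and its bound likewise depends on the curvature of the fold (see Remark \ref{rem.kappa}). For finite $N$, that proof uses two further topological renormalizations of the last return. We do not need them.
\end{rem}

The second line of \eqref{eq.growth} allows the periods to grow doubly exponentially. It is sharp already in the H\'enon family $F_{a,b}(x,y)=(x^2+a-by,x)$.

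\begin{thmb}
There is an absolute constant $c_1>0$ such that the following holds for H\'enon maps that are H\'enon-like on a rectangle $B\subset[-2,2]^2$. Let $\epsilon_0$ be the constant of Theorem A for $\alpha=1$.
\begin{enumerate}[i)]
\item Let $b>0$ be small in terms of $L$. If $F_{a,b}$ has nested $(L,\epsilon_0,b)$-regular returns with
$$r_n\leq c_1|\log b|\,R_n\quad\text{for all }n\geq0,$$
then $\Dis(F_{a,b}^{R_n},\gamma^n)$ is bounded by an absolute constant.
\item For every $\epsilon>0$, there are real parameters $(a,b)$, with $b>0$ arbitrarily small, such that $F_{a,b}$ has infinitely many nested $(2,\epsilon,b)$-regular, $1$-quadratic returns with
$$r_n\leq8|\log b|\,R_n\quad\text{for all }n\geq0,$$
and $\Dis(F_{a,b}^{R_n},\gamma^n)\geq R_n^{1/3}$ for every full horizontal leaf $\gamma^n$ of $\cB^n$.
\end{enumerate}
\end{thmb}

In part ii), the 1D profiles of the rescaled returns converge to a quartic polynomial $x^4+t_*$. So the renormalizations of a quadratic H\'enon map can leave the class of maps with a quadratic fold.

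We do not determine the best constant between $c_1$ and $8$. Nor do we know whether the first line of \eqref{eq.growth} can be removed for general maps.

\subsection{Sketch of the Proof}

As in \cite{CLPY2}, we project along the vertical foliations and finish with the Koebe Distortion Principle. The reduction to dimension one is different: we work with two levels at a time, and we build a single unimodal map that shadows the renormalization sequence.

The $m$th return is within roughly $\lambda^{R_m}$ of a unimodal map. If that map has bounded geometry, the error after $r$ iterates is at most $K^r\lambda^{R_m}$, which is small for $r\leq c|\log\lambda|R_m$. In Section \ref{sec.1d} we show that in this range, a deeper cycle meets the critical point only once, and the projections of its pieces barely overlap. For bounded type, a related structure was obtained in \cite{Y}. To bound derivatives from below, we adapt a lemma of Denker, Przytycki and Urba\'nski \cite{DPU}.

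In Section \ref{sec.shadow} we perturb the unimodal map of the upper level so that its renormalization is \emph{exactly} that of the lower level. The perturbations have summable nonlinearity. Working upward from the deepest level, we obtain one unimodal map, to which the real bounds of Appendix \ref{sec.app} apply. These bounds in turn supply the bounded geometry needed to go one level deeper.

For larger $r$, a cycle can pass through the fold twice, at two distinct critical points. The return map is then close to $(x^2+a_0)^2+a_1$. This phenomenon was predicted by Milnor \cite{Mi} and proved in the H\'enon family by Berger \cite{Be}. In Section \ref{sec.fail} we carry out a quantitative version of Berger's construction that reproduces itself near $a_0=0$. For small $a_0>0$ the return is still H\'enon-like, but its distortion is of order $1/a_0$.

\subsection{Notations and conventions}

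Rectangles and periodic domains are closed, and $X\Subset Y$ means that $X$ lies in the interior of $Y$. We write $\Jac F=|\det DF|$. The first coordinate of $F^j(p)$ is $x_j(p)$, so the second one is $x_{j-1}(p)$. For a 1D diffeomorphism, $NH:=H''/H'$ is its nonlinearity. Total variation is denoted by $\Var$. Unnumbered constants $C$ and $K$ may change from line to line.

\section{Precise Definitions}\label{sec.defn}

\subsection{Charts}

A diffeomorphism $F:B\to F(B)\Subset B$ of a rectangle is \emph{H\'enon-like} if $F(x,y)=(f(x,y),x)$ and each $f(\cdot,y)$ has exactly one critical point, which is non-degenerate. A domain $\cB$ is \emph{$R$-periodic} if $F^R(\cB)\Subset\cB$ and $F^i(\cB)\cap\cB=\varnothing$ for $0<i<R$. Its return is \emph{H\'enon-like} if there is a $C^2$-diffeomorphism $\Phi$ from $\cB$ onto a rectangle, preserving the horizontal foliation, such that $\Phi\circ F^R\circ\Phi^{-1}$ is H\'enon-like. The \emph{vertical leaves} of $\cB$ are the preimages of vertical segments under $\Phi$, and $E^v$ is their tangent direction. The horizontal direction is $E^h$. Thus $DF^R(E^v)=E^h$.

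The second coordinate of $\Phi$ has the form $\varphi(y)$. Composing both coordinates with $\varphi^{-1}$, we may assume that it is $y$. The H\'enon-like form then forces the first coordinate to be $x_{R-1}$. So the chart of the $n$th return is
$$
\Phi^n=(x_{R_n-1},y):\cB^n\to I^n\times J^n,
$$
and in this chart $F^{R_n}$ is $(X,y)\mapsto(g_n(X,y),X)$. The intervals $I^n$ are nested, and so are the $J^n$.

\subsection{Regularity}

The following definition is that of \cite{CLPY2}.

\begin{defn}
A return of period $R$ is \emph{$(L,\epsilon,\lambda)$-regular} if $\measuredangle(E^v,E^h)>1/L$ on $\cB$, and for $p\in\cB$, $q\in F^R(\cB)$, $1\leq j\leq R$ and $s\in\{0,1\}$, the numbers
$$
\frac{\|DF^j|_{E^v_p}\|^{s+1}}{(\Jac_pF^j)^s}\qquad\text{and}\qquad\frac{(\Jac_qF^{-j})^s}{\|DF^{-j}|_{E^h_q}\|^{s+1}}
$$
lie between $L^{-1}\lambda^{(1+\epsilon)j}$ and $L\lambda^{(1-\epsilon)j}$. Here $0<\lambda<1$, and we always take $\epsilon\leq1/6$.
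\end{defn}

\begin{defn}
The $n$th return is \emph{$\kappa$-quadratic} if
$$|\partial_Xg_n(X,y)|\geq\kappa\lambda^{2\epsilon R_n}|X-X_y|,$$
where $X_y$ is the critical point of $g_n(\cdot,y)$.
\end{defn}

\begin{rem}\label{rem.kappa}
By Lemma \ref{deriv} below, $|\partial_Xg_n|$ is at least $L^{-2}\lambda^{2\epsilon R_n}$ times the sine of the angle between the image of a horizontal leaf and the vertical foliation. So the condition holds when the tangencies between them are uniformly quadratic. This is the situation described in \cite[Theorem 3.5]{CLPY2}, whose constant $\kappa_F$ enters the bound of \cite[Theorem 6.5]{CLPY2}. We take $\kappa$ as part of the data. For finite $N$, some $\kappa>0$ always works.
\end{rem}

\subsection{Profiles}

Throughout the proof of Theorem A, we fix the height $y_*$ of the segment whose distortion is to be bounded. At each level $n$ with $y_*\in J^n$, define
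$$
\Gamma^n:=\{x:(x,y_*)\in\cB^n\},\qquad h_n:=x_{R_n-1}(\cdot,y_*):\Gamma^n\to I^n.
$$
The chart $\Psi^n:=(h_n^{-1}\circ x_{R_n-1},y):\cB^n\to\Gamma^n\times J^n$ is the identity on $\Gamma^n\times\{y_*\}$. In this chart, $F^{R_n}$ becomes
$$
G_n(u,y)=(t_n(u,y),h_n(u)).
$$
The \emph{profile} $T_n:=t_n(\cdot,y_*)$ is unimodal, and $T_n(\Gamma^n)\Subset\Gamma^n$. Let $\mathsf c_n$ be its critical point. We can write $T_n=v_n\pm H_n^2$ with $H_n$ a diffeomorphism, which we extend affinely to a $C^1$-diffeomorphism of $\bbR$. After an isometry of the $u$-line, $T_n=H_n^2$. We call this the \emph{normalized coordinate} of level $n$.

A $C^1$-diffeomorphism $H$ of $\bbR$ is \emph{$A$-bounded} if $|H'|^{\pm1}\leq A$, it is affine outside an interval $\Gamma\ni c$ of length at most $A$, and on $\Gamma\setminus\{c\}$,
$$
NH(u)=\frac{\beta(u)}{u-c},\qquad\text{where }\beta(c)=0\text{ and }\|\beta\|_{C^\alpha}\leq A.
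$$
Then $|NH(u)|\leq A|u-c|^{\alpha-1}$, so $\Var\log|H'|\leq2A^2/\alpha$.

\begin{lem}\label{root}
Let $A\geq2$ and $c\in\Gamma$. Suppose that $T'(c)=0$, that $|\Gamma|,\|T'\|_{C^{1+\alpha}}\leq A$, and that $|T'(u)|\geq|u-c|/A$ on $\Gamma$. Then $T=T(c)\pm H^2$, where $H$ is $A^C$-bounded for an absolute constant $C$.
\end{lem}

\begin{proof}
Assume $T''(c)>0$, and write $T'=(u-c)p$ and $T-T(c)=(u-c)^2q$. By Taylor's formula, $p$ and $q$ are weighted integrals of $T''$, so their $C^\alpha$-norms are at most $A$. Also $p\geq1/A$ and $q\geq1/(2A)$. For $H=(u-c)\sqrt q$ we get $H'=p/(2\sqrt q)$ and $\beta=T''/p-p/(2q)$.
\end{proof}

Finally, define two functions of $X=h_n(x)\in I^n$ by
$$
\psi_n(X):=H_n(x),\qquad\tau_n(X):=D_{(x,y_*)}F^{R_n}(1,0)\big/h_n'(x).
$$
The second component of $\tau_n$ equals $1$, and
\begin{equation}\label{eq.factor}
\|D_{(x,y_*)}F^{R_n}(1,0)\|=|H_n'(x)|\cdot\frac{\|\tau_n(X)\|}{|\psi_n'(X)|}.
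\end{equation}

\section{Estimates on the Straightening Charts}

A quantity is \emph{$n$-tame} if it is bounded by an absolute power of $\bfM R_n\lambda^{-\epsilon R_n}$. The estimates of this section are pointwise counterparts of those in \cite[Section 3]{CLPY2}.

\begin{lem}\label{deriv}
Let $p\in\cB^n$, $R=R_n$ and $p_i=F^i(p)$. Put $b_j:=\|DF^j|_{E^v_p}\|$ and $a_j:=\Jac_pF^j/b_j$. For $0\leq i\leq j\leq R$, the following hold.
\begin{enumerate}[i)]
\item $a_R^{\pm1}\leq L^2\lambda^{-2\epsilon R}$, $\ \|\nabla x_{R-1}(p)\|=a_R$ and $|\partial_xx_{R-1}(p)|\geq a_R/(2L)$.
\item $\|D_{p_i}F^{j-i}\|$ is $n$-tame.
\item $\|D_pF^j\|\leq(\bfM\lambda^{-\epsilon(R-j+1)})^Ca_R$ for an absolute constant $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Regularity gives
$$
a_j^{\pm1}\leq L^2\lambda^{-2\epsilon j},\qquad (a_j/a_R)^{\pm1}\leq L^2\lambda^{-2\epsilon(R-j)},\qquad b_j\leq La_j,
$$
$$
b_j/b_i\leq L^2\lambda^{(1-\epsilon)(j-i)-2\epsilon\min\{i,R-j\}}.
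$$
Use orthonormal frames along the orbit whose second vectors span $DF^j(E^v_p)$. Then $D_{p_i}F^{j-i}$ is triangular, with diagonal entries of moduli $a_j/a_i$ and $b_j/b_i$. Its remaining entry is at most
$$
\bfM\sum_{i\leq l<j}\frac{a_l}{a_i}\cdot\frac{b_j}{b_{l+1}}.
$$
This gives ii). For $i=0$, the $l$th term is at most $L^4a_R\lambda^{-4\epsilon(R-j+1)}\lambda^{(1-3\epsilon)(j-l-1)}$, which gives iii). For i), recall that $x_{R-1}$ is the second coordinate of $F^R$, and that $DF^R(E^v)$ is horizontal.
\end{proof}

\begin{prop}\label{charts}
There is an absolute constant $C_1\geq1$ such that the following hold with
$$
A_m:=(\bfM R_m\lambda^{-\epsilon R_m})^{C_1}\qquad\text{and}\qquad\theta_m:=A_m\lambda^{R_m}.
$$
\begin{enumerate}[i)]
\item $\|DG_m\|_{C^{1+\alpha}}$, $\|1/h_m'\|$ and $\|\tau_m\|_{C^1}$ are at most $A_m$, and $\|\partial_yt_m\|_{C^1}\leq\theta_m$.
\item If the $m$th return is $\kappa$-quadratic, then $|T_m'(u)|\geq|u-\mathsf c_m|/A_m$.
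\item For $n>m$, the vertical leaves of $\cB^n$ satisfy $|du/dy|\leq\theta_m$ in the chart $\Psi^m$, provided $\theta_m\leq1$.
\item In that case, $\|\tau_n-\tau_m\|\leq\theta_m$ on $I^n$, and $|T_m'(h_m^{-1}\circ h_n(\mathsf c_n))|\leq\theta_m$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, tame means $m$-tame, and \emph{small} means at most a tame multiple of $\lambda^{R_m}$. By Lemma \ref{deriv}, $(D\Phi^m)^{\pm1}$ is tame. So the maps $F^i\circ(\Phi^m)^{-1}$, $i\leq R_m$, have tame Lipschitz constants on the rectangle. Consider the formula
\begin{equation}\label{eq.chain}
D^2_{p_i}F^{j-i}=\sum_{i\leq l<j}D_{p_{l+1}}F^{j-l-1}\cdot D^2_{p_l}F\,(D_{p_i}F^{l-i},D_{p_i}F^{l-i}).
\end{equation}
It shows first that these second derivatives are tame, and then that they have tame $\alpha$-H\"older constants as functions of $\Phi^m(p)$. Hence $D(\Psi^m)^{-1}$, $DG_m$ and $\tau_m$ have tame $C^{1+\alpha}$-norms, and ii) follows as well. Next, $\partial_yt_m=-\det DG_m/h_m'$. The function $\Jac F^{R_m}$ is small on $\cB^m$, and its logarithmic derivative is tame. This proves i).

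Let $w$ be a unit vector tangent to a vertical leaf of $\cB^n$, in the chart $\Psi^m$. By regularity of the $n$th return at time $R_m$, the vector $DG_m(w)$ is small. Its second component is $h_m'\,du(w)$. This proves iii).

Let $r=R_n/R_m$ and $x\in\Gamma^n$. Put $(u,y)=G_m^{r-1}(x,y_*)$ and $(\xi,\eta)=DG_m^{r-1}(1,0)$. Then $h_m(u)=h_n(x)$ and $h_m'(u)\xi=h_n'(x)$. By Lemma \ref{deriv} i) and iii), applied at level $n$ with $j=R_n-R_m$, the ratio $\eta/\xi$ is tame. Therefore
$$
DG_m^r(1,0)/h_n'(x)-\big(T_m'(u)/h_m'(u),\,1\big)
$$
is small. So is $G_m(u,y)-G_m(u,y_*)$. Applying $D(\Psi^m)^{-1}$ gives the first claim of iv). For $x=\mathsf c_n$, the vector $DG_m^r(1,0)$ is tangent to a vertical leaf of $\cB^n$, and the second claim follows from iii).
\end{proof}

\section{1D-Like Reduction}\label{sec.1d}

\subsection{Admissible steps}

Fix levels $m<n$, let $r:=R_n/R_m\geq2$, and work in the chart $\Psi^m$. Objects of level $m$ carry no index, and objects of level $n$ carry a hat. The two critical points are $c$ and $\hat c$. Put $d(u):=|u-c|/|\Gamma|$.

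\begin{defn}
The step from $m$ to $n$ is \emph{$(\Lambda,\theta)$-admissible} if $A_m\leq\Lambda$, $\theta_m\leq\theta\leq 1$, and for some $K\geq2$,
\begin{equation}\label{eq.adm}
K^{-1}d(u)\leq|T'(u)|\leq Kd(u)\quad\text{on }\Gamma,\qquad\text{and}\qquad K^r\leq\Lambda.
\end{equation}
\end{defn}

In this section we consider a \emph{sequence} of admissible steps with
$$
\log(1/\theta)/\log\Lambda\to\infty.
$$
Everything except $\alpha$ may vary along the sequence. A quantity is
\begin{itemize}
\item \emph{moderate} if its modulus is eventually at most $\Lambda^C$ for some fixed $C$;
\item \emph{definite} if its reciprocal is moderate;
\item \emph{negligible} if its modulus is eventually at most $\Lambda^{-C}$ for every fixed $C$.
\end{itemize}
We write $a\approx b$ if $a-b$ is negligible. Along a subsequence, any given quantity is either definite or negligible, and we pass to subsequences without comment. Since points and times may vary along the sequence, all statements are uniform in them. The sequence is eliminated in Proposition \ref{match}.

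Note that $r$ is moderate. Also $|\Gamma|$ is definite, because $(K|\Gamma|)^{-1}\leq|T''(c)|\leq\Lambda$. Let $u_j$ be the first coordinate of $G^j$.

\begin{lem}\label{approx}
For $1\leq j\leq4r$, the $C^{1+\alpha}$-norms of $DG^j$ and $DT^j$ are moderate, $\partial_yG^j\approx0$, and $u_j(\cdot,y)\approx T^j$ in $C^2(\Gamma)$.
\end{lem}

\begin{proof}
In the norm $|du|+|dy|/\Lambda$ we have $\|DG\|\leq2K$, and $(2K)^{4r}$ is moderate. The first claim follows as in \eqref{eq.chain}, and the second follows from $\partial_yG\approx0$. We have $|u_{j+1}-T(u_j)|\leq\theta\Lambda$, so $u_j\approx T^j$ in $C^0$. Interpolation between $C^0$ and $C^{2+\alpha}$ on the definite interval $\Gamma$ gives the last claim.
\end{proof}

Let $\hG_j$ be the projection of the curve $\gamma_j:=G^j(\hG\times\{y_*\})$ to the $u$-line. By Proposition \ref{charts} iii) and iv),
\begin{equation}\label{eq.near}
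\hG_j\text{ lies in a negligible neighborhood of }T^{j\bmod r}(\hG)\quad\text{for all }j\geq0,
\end{equation}
\begin{equation}\label{eq.crit}
T^{r-1}(\hat c)\approx c.
\end{equation}
The points of $G^j(\hat\cB)$ are said to have \emph{phase} $j\bmod r$. The sets $G^j(\hat\cB)$, $0\leq j<r$, are compact and disjoint. So the forward orbits of two points of different phases are never asymptotic.

\subsection{Passing near the critical point}

\begin{lem}\label{sink}
Let $1\leq j\leq2r$, and let $U\subset\bbR$ be an interval. Suppose that $T^j(U\cap\Gamma)$ lies in $U$ at a definite distance from its ends, and that $1-|DT^j|$ is positive and definite on $U\cap\Gamma$. Then $G^j$ is a contraction of $(U\cap\Gamma)\times J$ into itself, in a suitable norm.

In particular, suppose that $T^j(u)\approx u$ and that $1-|DT^j(u)|$ is positive and definite. Then no two points of different phases have first coordinates $\approx u$.
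\end{lem}

\begin{proof}
Apply Lemma \ref{approx}, using the norm $|du|+\eta|dy|$ with a small definite $\eta$. For the second claim, let $U$ be a small definite interval centered at $u$.
\end{proof}

Part i) of the next lemma and its inductive proof are adapted from \cite{DPU}. Here the period of the cycle is what rules out attracting orbits.

\begin{lem}\label{dpu}
Let $z\in\Gamma$.
\begin{enumerate}[i)]
\item The product of the numbers $|T'(T^lz)|$, $0\leq l<r$, with the smallest one omitted, is definite. So is any subproduct of it.
\item For $j\leq r$, the sum $|DT^j(z)|+|D^2T^j(z)|$ is definite.
\item For $j\leq2r$, the map $T^j$ sends definite intervals to definite intervals.
\end{enumerate}
\end{lem}

\begin{proof}
Put $z_l=T^lz$, $K'=36K$, $d_l=\max\{d(z_l),K'^{-r}\}$ and $e_l=-\log(K'd_l)$. Let $0\leq i<j<r$, and suppose that $e_l\leq e:=\min\{e_i,e_j\}$ for all $i<l<j$. We claim that
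\begin{equation}\label{eq.partial}
e+\sum_{i<l\leq k}e_l<0\quad\text{for some }i\leq k<j.
\end{equation}
Suppose not. Let $\rho=\max\{d_i,d_j\}|\Gamma|$ and $U=[c-4\rho,c+4\rho]$. Within distance $5\rho$ of $z_l$, we have $|T'|\leq\frac16\exp(-e_l)$ for $i<l<j$, and $|T'|\leq\frac16\exp(-e)$ for $l=i$. By induction on $l$, the set $T^{l-i}(U\cap\Gamma)$ stays within $5\rho$ of $z_l$, and $|DT^{l-i}|\leq1/6$ on $U\cap\Gamma$, for $i<l\leq j$. Hence $T^{j-i}(U\cap\Gamma)\subset[c-2\rho,c+2\rho]$, and Lemma \ref{sink} applies. By \eqref{eq.crit}, the strip over $U$ contains a point of phase $r-1$. This point is asymptotic to its image under $G^{j-i}$, which has a different phase. This contradiction proves \eqref{eq.partial}.

Now consider a block of consecutive indices that is adjacent to an index $j$, with $e_l\leq e_j$ throughout the block. We show by induction on its length that $\sum e_l\leq0$ over the block. Let $i$ maximize $e_l$ in the block. The part of the block on the side of $i$ away from $j$ has non-positive sum, by induction. By \eqref{eq.partial}, $e_i$ together with an initial part of the indices between $i$ and $j$ has negative sum. The remaining indices form a block adjacent to $\max\{i,j\}$, and the induction hypothesis applies again.

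Apply this on both sides of an index $l_0$ where $d(z_l)$ is smallest. We get $\prod_{l\neq l_0}K'd_l\geq1$. Since each $d_l\leq1$, it follows that $d_l>K'^{-r}$, and so $d_l=d(z_l)$, for $l\neq l_0$. Together with \eqref{eq.adm}, this proves i).

If $DT^j(z)\approx0$, then by i) we have $z_l\approx c$ for exactly one $l<j$. Therefore
$$D^2T^j(z)\approx DT^{j-l-1}(z_{l+1})\,T''(c)\,DT^l(z)^2,$$
which is definite. This proves ii). If $j\leq r$ and a definite interval had negligible image, then $DT^j$ and $D^2T^j$ would be negligible on it by interpolation, contrary to ii). Applying this twice gives iii).
\end{proof}

\subsection{1D-Like Structure}

\begin{lem}\label{cross}
Suppose that $\hG_j$ is at a definite distance from $c$ for all $j\geq j_0$ with $j\not\equiv-1\pmod r$. Let $i,j\geq j_0$ be distinct modulo $r$. Then every point of $\hG_i\cap\hG_j$ is within $\delta:=\sqrt\theta$ of an end of $\hG_i$.
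\end{lem}

\begin{proof}
Suppose that the projection of $q\in\gamma_j$ violates the claim, and write $G^l(q)=(z_l,y_l)$. We construct arcs $\sigma_l\subset\gamma_{i+l}$, with $\sigma_{l+1}\subset G(\sigma_l)$, such that $\sigma_l$ lies in the strip $|u-z_l|\leq\delta^{l+1}$ and joins its two sides.

The arc $\sigma_0$ exists by assumption. On $\sigma_l$ we have $|y-y_l|\leq\Lambda\delta^l$. The point $z_l$ lies in $\hG_{i+l}\cap\hG_{j+l}$, so $|T'|\geq\Lambda^{-C}$ on the strip, with $C$ independent of $l$. Hence the ends of $\sigma_l$ are mapped to opposite sides of $u=z_{l+1}$, at distance at least
$$\Lambda^{-C}\delta^{l+1}-\theta\Lambda\delta^l\geq\delta^{l+2}.$$
This gives $\sigma_{l+1}$. A point of $\bigcap_lG^{-l}(\sigma_l)$ has phase $i$ and is asymptotic to $q$, a contradiction.
\end{proof}

\begin{prop}\label{structure}
For $0\leq i\leq r-2$, the interval $T^i(\hG)$ is at a definite distance from $c$. The derivative $DT^{r-1}$ is definite on $\hG$. For $0<j<r$, every point of $T^j(\hG)\cap\hG$ is at a negligible distance from $\partial\hG$.
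\end{prop}

\begin{proof}
By \eqref{eq.near} and Lemmas \ref{dpu} and \ref{cross}, the first claim implies the other two.

Write $z\approx\partial\hG$ if $z$ is at a negligible distance from an end of $\hG$. The function $u_{r-1}(\cdot,y_*)=h^{-1}\circ\hat h$ is monotone on $\hG$. By Lemmas \ref{approx} and \ref{dpu} ii), it follows that
\begin{equation}\label{eq.mono}
z\in\hG\ \text{ and }\ T^l(z)\approx c\ \text{ for some }l\leq r-2\quad\Longrightarrow\quad z\approx\partial\hG.
\end{equation}
Suppose that the first claim fails for some $i$. Then points of the two phases $i$ and $r-1$ have first coordinates $\approx c$. By Lemma \ref{sink},
\begin{equation}\label{eq.nosink}
T^j(c)-c\ \text{ is definite for }1\leq j\leq2r.
\end{equation}

We show that the hypothesis of Lemma \ref{cross} holds with $j_0=2r$. If it does not, then there are $z_0,z_1,z_2\in\hG$ and $l\leq r-2$ with
$$
T^r(z_0)\approx z_1,\qquad T^r(z_1)\approx z_2,\qquad T^l(z_2)\approx c.
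$$
By \eqref{eq.mono}, $z_2\approx\partial\hG$. Suppose that $z_{k+1}\approx\partial\hG$ while $z_k$ is at a definite distance from $\partial\hG$. Since $T^r(\hG)$ lies in a negligible neighborhood of $\hG$, we must have $DT^r(z_k)\approx0$. By Lemma \ref{dpu} i) and \eqref{eq.mono}, $T^{r-1}(z_k)\approx c$. Then $T^{l+1}(c)\approx c$ or $T^{r+l+1}(c)\approx c$, contrary to \eqref{eq.nosink}. So all three points are $\approx\partial\hG$, and two of them are close to the same end. It follows that $T^r(z_2)\approx z_2$ or $T^{2r}(z_2)\approx z_2$. Applying $T^l$ again contradicts \eqref{eq.nosink}.

By \eqref{eq.near}, each of $\hG_i$ and $\hG_{r-1}$ contains points $\approx c$ and $\approx T^r(c)$. So they overlap in a definite interval. By Lemma \ref{dpu} iii), so do $\hG_{i+2r}$ and $\hG_{3r-1}$. This contradicts Lemma \ref{cross}.
\end{proof}

From now on we use the normalized coordinate of level $m$, and extend $T=H^2$ to $\bbR$. The extension has moderate second derivative. By Proposition \ref{structure},
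$$M:=H\circ T^{r-1}$$
is a diffeomorphism with definite derivative on a definite neighborhood of $\hG$. We have $T^r=M^2$, and the zero of $M$ is $\approx\hat c$.

\begin{prop}\label{compare}
We have $\hat T=\hat v+\hat H^2$ with $\hat v\approx0$. Choose the sign of $\hat H$ so that $\hat H'M'>0$, and let $s\approx1$. Then on any negligible neighborhood of $\hG$, the map $\chi_s:=M^{-1}\circ(\sqrt s\,\hat H)$ satisfies
$$
\chi_s\approx\Id,\qquad\chi_s'\approx1,\qquad\Var\log\chi_s'\approx0.
$$
Moreover, $|\hat\psi'/\psi'|\approx1$ on $\hat I$.
\end{prop}

\begin{proof}
Let $\zeta=u_{r-1}(\cdot,y_*)$. The points $(\hat T(u),y_*)$ and $G^r(u,y_*)$ lie on the same vertical leaf of $\hat\cB$. So $\hat T\approx T^r$ in $C^0$, and $\zeta\circ\hat T=u_{2r-1}(\cdot,y_*)$. Differentiate this identity twice and compare with $T^{r-1}\circ T^r=T^{2r-1}$. Since $\zeta'$ is definite, Lemma \ref{approx} shows that $\hat T\approx M^2$ in $C^2(\hG)$, and that $\|\hat T'\|_{C^{1+\alpha}}$ is moderate.

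In particular, $\hat v\approx0$ and $\hat T''(\hat c)\approx2M'(\hat c)^2$. Considering separately $u\approx\hat c$ and $u-\hat c$ definite, we see that $\hat T'(u)/(u-\hat c)$ is positive and definite. By Lemma \ref{root}, both $H$ and $\hat H$ are $\Lambda^C$-bounded.

At points of $\hG$ at a definite distance from $\hat c$, taking square roots gives $\hat H\approx M$ together with two derivatives. At points $\approx\hat c$, we have $\hat H\approx M\approx0$ and $\hat H'\approx M'$. So $\chi_s\approx\Id$ in $C^1$. The function
$$N\chi_s=N\hat H-(NM\circ\chi_s)\chi_s'$$
is negligible outside the $\rho$-neighborhood of $\{\hat c\}\cup\partial\hG$, for any definite $\rho$. The integral of its modulus over that neighborhood is at most $\Lambda^C\rho^\alpha$, with $C$ independent of $\rho$. Hence $\int|N\chi_s|\approx0$.

The last claim follows from $\hat h'=(h'\circ\zeta)\zeta'$ and $\hat H'\approx(H'\circ\zeta)\zeta'$.
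\end{proof}

\section{Shadowing by a Unimodal Map}\label{sec.shadow}

Let $H$ be a $C^1$-diffeomorphism of $\bbR$, and let $T=H^2$. An interval $\Gamma=[\ell_-,\ell]$ is \emph{restrictive of period $P$ for $H$} if
$$
0\in T^P(\Gamma)\subset\Gamma,\qquad T^P(\ell)<\ell,\qquad T^j(\Gamma)\cap\Gamma=\varnothing\quad\text{for }0<j<P.
$$
Its \emph{renormalization} is $H\circ T^{P-1}|_\Gamma$. The intervals $T^j(\Gamma)$, $0\leq j<P$, are then pairwise disjoint. Their convex hull is restrictive of period $1$, because $T$ attains its maximum over an interval at an endpoint. In the normalized coordinate, $\Gamma^n$ is restrictive of period $1$ for $H_n$.

An increasing $C^1$-diffeomorphism $\phi$ of $\bbR$ is \emph{$\eta$-small} if
$$\sup|\phi-\Id|+\sup|\log\phi'|+\Var\log\phi'\leq\eta.$$
In the next statement, each level is written in its own normalized coordinate.

\begin{prop}\label{match}
There is $C_2=C_2(\alpha)\geq2$ such that every $(\Lambda,\Lambda^{-C_2})$-admissible step has the following properties.
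\begin{enumerate}[i)]
\item $\big|\log|\hat\psi'/\psi'|\big|\leq1/\Lambda$ on $\hat I$.
\item Let $\hat\phi$ be $\Lambda^{-C_2}$-small. Let $\Gamma^*$ be restrictive of period $1$ for $\hat H\circ\hat\phi$, and contained in the $\Lambda^{-C_2}$-neighborhood of $\hG$. Then there exist a $\Lambda^{-1}$-small $\phi$ and a number $s$ with $|s-1|\leq1/\Lambda$, such that $s\Gamma^*$ is restrictive of period $r$ for $H\circ\phi$, with renormalization
$$
u\mapsto\sqrt s\,\hat H\circ\hat\phi(u/s).
$$
The orbit of $s\Gamma^*$ lies in the $\Lambda^{-1}$-neighborhood of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
If no $C_2$ works, then there is a sequence of counterexamples of the kind considered in Section \ref{sec.1d}. So it suffices to prove the claims along a subsequence, with negligible errors in place of $\Lambda^{-C_2}$ and $\Lambda^{-1}$. The two normalized coordinates differ by a negligible translation, which does not affect Proposition \ref{compare}. That proposition gives i).

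Write $\Gamma^*=[\ell_-,\ell]$, $Q=T^r$ and $\ell'=(\hat H\circ\hat\phi(\ell))^2<\ell$. For $s\approx1$, define $\phi_s$ on $s\Gamma^*$ by $\phi_s(su):=\chi_s(\hat\phi(u))$. Put
$$
E_s:=\phi_s(s\Gamma^*),\qquad w_s:=\phi_s(s\ell),\qquad\omega_s:=\min\bigcup_{0<j<r}T^j(E_s).
$$
Note that $Q(w_s)=s\ell'$. We will find $s\approx1$ such that
\begin{equation}\label{eq.gap}
\omega_s>s\ell\qquad\text{and}\qquad\frac{w_s-s\ell}{\omega_s-s\ell}\approx0.
\end{equation}

This suffices. Indeed, extend $\phi_s'$ continuously and piecewise affinely, so that the resulting map $\phi$ is a translation near $-\infty$ and is the identity on $[\omega_s,\infty)$. By \eqref{eq.gap}, the required mean slope on $[s\ell,\omega_s]$ is $\approx1$. So by Proposition \ref{compare}, $\phi$ can be made $\eta$-small with $\eta\approx0$. The intermediate images of $s\Gamma^*$ under $T\circ\phi$ lie in $[\omega_s,\infty)$, where $T\circ\phi=T$. So the renormalization is $M\circ\phi_s$, as required.

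Let $u_+=\max\hG$. By Proposition \ref{structure}, the intervals $T^j(\hG)$, $0<j<r$, lie at a definite distance to the right of $0$. They also lie to the right of $u_+$, up to a negligible error. Hence $\omega_1-\ell$ is either positive and definite, or negligible. In the first case, take $s=1$.

Assume that $\omega_1\approx\ell$. Then $\ell\approx u_+$ is definite, and some $\hG_j$ with $0<j<r$ contains a point $\approx\ell$. By \eqref{eq.near}, $Q(\ell)$ is at a negligible distance from both $\hG$ and $\hG_j$. So $Q(\ell)\approx\ell$. Let $\mu=Q'(\ell)$. Since $Q(\hG)$ lies in a negligible neighborhood of $\hG$, the number $\mu$ cannot be negative and definite. By Lemma \ref{sink}, $1-|\mu|$ cannot be positive and definite. Two cases remain.

\emph{Case 1: $\mu\approx1$.} Let $\eta>0$ be a negligible upper bound for $|\omega_1-\ell|$, $|\mu-1|$, $|Q(\ell)-\ell|$ and $|\ell'-\ell|$. Take $s=1-\sqrt\eta$. Both $Q(s\ell)$ and $Q(w_s)$ are within $\Lambda^C\eta$ of $s\ell$, so $|w_s-s\ell|\leq\Lambda^C\eta$. The interval $\hat H\circ\hat\phi(\Gamma^*)$ contains $0$, so $E_s\subset E_1$ and $\omega_s\geq\omega_1$. Thus $\omega_s-s\ell\geq\ell\sqrt\eta/2$, which gives \eqref{eq.gap}.

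\emph{Case 2: $\mu-1$ is positive and definite.} The function $s\mapsto Q(s\ell)-s\ell'$ is negligible at $s=1$ and has definite derivative there. So it has a zero $s\approx1$, and then $w_s=s\ell$. It remains to show that $\omega:=\omega_s>s\ell$.

Suppose that $\omega\leq s\ell$. Then $\omega\approx s\ell$, so $[\omega,s\ell]\subset E_s$. Since $Q(s\ell)<s\ell$ and $Q'>1$ near $\ell$, we have $Q(\omega)<\omega$. Write $\omega=T^j(z)$ with $z\in E_s$ and $0<j<r$. Then $Q(z)=T^{r-j}(\omega)\geq\omega$, while $Q(z)\in s\Gamma^*$. So $Q(z)\in E_s$, and $Q(\omega)=T^j(Q(z))\geq\omega$. This is a contradiction.
\end{proof}

\section{A Priori Bounds}

\subsection{Chains of levels}

Put $\Lambda_l:=\lambda^{-R_l/(2C_2)}$. A \emph{chain} is a sequence of levels $m=n_0<\ldots<n_k=n$ such that $\Lambda_m\geq10$ and $R_{n_{i+1}}\geq C_2R_{n_i}$ for $i\leq k-2$. It is \emph{admissible} if the step from $n_i$ to $n_{i+1}$ is $(\Lambda_{n_i},\Lambda_{n_i}^{-C_2})$-admissible for each $i<k$.

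\begin{prop}\label{chain}
Consider an admissible chain. Suppose that $H_m$ is $A$-bounded, and that $\log\|\tau_m\|$ and $\log|\psi_m'|$ have $C^\alpha$-norms at most $A$. Then
$$\Dis(H_n,\Gamma^n)\qquad\text{and}\qquad\Dis(F^{R_n},\Gamma^n\times\{y_*\})$$
are at most $K(A,\alpha)$. If $k\geq k(A,\alpha)$, then both are at most an absolute constant $K_0$.
\end{prop}

\begin{proof}
Start at level $n$ with $\hat\phi=\Id$ and $\Gamma^*=\Gamma^n$. Apply Proposition \ref{match} to the steps in decreasing order. After each application, the convex hull of the orbit of $s\Gamma^*$ serves as the next $\Gamma^*$. The errors are small enough to continue, because $\Lambda_{n_i}^{-1}\leq\Lambda_{n_{i-1}}^{-C_2}$ for $1\leq i<k$.

We arrive at a $1$-small $\phi$ such that $H_m\circ\phi$ has nested restrictive intervals of periods $R_{n_i}/R_m$, $0\leq i\leq k$. The last renormalization is $\sqrt s\,H_n(\cdot/s)$ on $s\Gamma^n$. Here $1/2\leq s\leq2$, since $\sum_{i<k}\Lambda_{n_i}^{-1}\leq1/5$. Theorem \ref{real} gives the claims for $H_n$. It also gives $|H_n(\Gamma^n)|\leq K\vartheta^k$, where $K$ and $\vartheta<1$ depend only on $A$ and $\alpha$.

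By Propositions \ref{charts} iv) and \ref{match} i), the function $\log(\|\tau_n\|/|\psi_n'|)$ differs from $\log(\|\tau_m\|/|\psi_m'|)$ by at most $1$ on $I^n$. The same estimate bounds $|\psi_n'|$ from below, so $|I^n|\leq K\vartheta^k$. Therefore the oscillation of $\log(\|\tau_n\|/|\psi_n'|)$ is bounded in terms of $A$, and is at most $3$ for large $k$. The result follows from \eqref{eq.factor}.
\end{proof}

\subsection{The proof of Theorem A}

Set
$$
\epsilon_0:=\frac1{12C_1C_2^2}\qquad\text{and}\qquad c_0:=\frac1{2C_2^3\log(8K_0^2)}.
$$
Choose $R_*\geq2$ so that
\begin{equation}\label{eq.depth}
\bfM R\leq\lambda^{-\epsilon R}\quad\text{and}\quad\lambda^{-R/(2C_2)}\geq10\qquad\text{for all }R\geq R_*.
\end{equation}
Levels with $R_n<R_*$ are covered by Lemma \ref{deriv}. For $R_l\geq R_*$ we have
$$A_l\leq\lambda^{-2C_1\epsilon R_l}\leq\Lambda_l\qquad\text{and}\qquad\theta_l\leq\Lambda_l^{-C_2}.$$
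Let $m$ be the first such level. We will take $\bar R\geq R_*$, so $R_m\leq R_*\epsilon_0/\epsilon$. By Proposition \ref{charts} and Lemma \ref{root}, level $m$ satisfies the hypotheses of Proposition \ref{chain} with a constant $A$ that depends only on the data.

Given $n\geq m$, form a chain from $n_0=m$ to $n$ as follows. Let $n_{i+1}$ be the first level whose period is at least $C_2R_{n_i}$, or $n$ if that comes earlier. Take $\bar R$ so large that $c_0|\log\lambda|\bar R\geq\epsilon_0/\epsilon$. By \eqref{eq.growth}, the ratio $r$ of the step starting at $l=n_i$ satisfies
\begin{equation}\label{eq.ratio}
r\leq\begin{cases}C_2\epsilon_0/\epsilon&\text{if }R_l<\bar R/C_2,\\ C_2^2c_0|\log\lambda|R_l&\text{if }R_l\geq\bar R/C_2.\end{cases}
\end{equation}
Increasing $\bar R$, we can therefore ensure that $R_{n_i}\geq\bar R/C_2$ implies $i\geq k(A,\alpha)$. By Proposition \ref{chain}, it remains to verify \eqref{eq.adm} for each step. We do so by induction on $i$.

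First, $\max|T_l'|\geq1/2$. Otherwise $G_l$ would contract the norm $|du|+|dy|/(4\Lambda_l)$, and could not have a periodic domain of period $r\geq2$. In particular, $|\Gamma^l|\geq1/(2A_l)$.

If $R_l<\bar R/C_2$, then by Proposition \ref{charts} we can take $K=A_l^3$. By \eqref{eq.ratio} and the choice of $\epsilon_0$, we have $K^r\leq\Lambda_l$.

If $R_l\geq\bar R/C_2$, apply Proposition \ref{chain} to the admissible chain $n_0<\ldots<n_i$. It gives $\Dis(H_l,\Gamma^l)\leq K_0$. So the function $|T_l'|/d$ varies by a factor of at most $K_0^2$. Its maximum is at least $1/2$. Its minimum is at most $8$, because $T_l(\Gamma^l)\subset\Gamma^l$. Hence we can take $K=8K_0^2$. By \eqref{eq.ratio} and the choice of $c_0$, we have $K^r\leq\Lambda_l$. \qed

\subsection{The proof of Theorem B i)}

Take $\alpha=1$, $\epsilon=\epsilon_0$ and $\lambda=b$. The constant $\kappa$ will not be used, so $\bfM$ depends only on $L$. For small $b$, \eqref{eq.depth} holds for all $R\geq1$. Proposition \ref{charts} holds for $m=0$, since $\Psi^0=\Id$ and $\partial_yt_0=-b$. So chains may start at $m=0$.

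The map $H_0$ is an isometry, $\psi_0(X)=X$ and $\tau_0(X)=(2X,1)$. Thus Proposition \ref{chain} bounds both distortions by an absolute constant $K_1$, for admissible chains of any length. The last paragraph of the previous proof now applies to every step, with $K_1$ in place of $K_0$ and $c_1:=(2C_2^3\log(8K_1^2))^{-1}$ in place of $c_0$. \qed

\section{Failure of A Priori Bounds}\label{sec.fail}

In this section we prove Theorem B ii). The use of two itineraries and of cross maps to obtain a composition of two quadratic maps follows Berger \cite{Be}. We need to control the period and to repeat the construction near a quartic map, so we give a direct proof. The notation is independent of Sections 4--6.

\subsection{Two polynomial families}

For $d=1$, let $P(x)=x^2+t$. For $d=2$, let $P(x)=(x^2+w)^2+t-w^2$. Thus $P$ is a composition of $d$ maps $x^2+a_j$, where $a_0=t$ if $d=1$, and $(a_0,a_1)=(w,t-w^2)$ if $d=2$. Let $-s$ be the negative fixed point of $P$, let $-\mu$ be its multiplier, and let $\bar z$ be the negative solution of $P(\bar z)=s$.

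We work near the parameter $w=0$, $t=t_*$ at which $t=\bar z$, so that $0\mapsto t\mapsto s\mapsto-s$. With $D=2^d$, the number $\varrho=s^{D-1}$ is then the positive root of $\varrho(1+\varrho)^D=2+\varrho$. To three decimal places,
$$
(t_*,s_*,\mu_*)=\begin{cases}(-1.544,\ 0.839,\ 1.679)&\text{if }d=1,\\(-1.186,\ 0.792,\ 1.988)&\text{if }d=2.\end{cases}
$$
At this parameter,
\begin{equation}\label{eq.trans}
\partial_t(t-\bar z)=1-\frac{1+(1+\mu)^{-1}}{|P'(t_*)|}>0.
\end{equation}
For $d=2$, the equation $t=\bar z$ therefore defines an analytic curve $t(w)$. Differentiating $P(-s)=-s$ and $P(t)=s$ along it at $w=0$ gives
$$(4s^3+1)\dot s+\dot t=-2s^2,\qquad(4t^3+1)\dot t-\dot s=-2t^2.$$
Hence $\dot s=-0.62\ldots$, and
\begin{equation}\label{eq.mudot}
\dot\mu=12s^2\dot s+4s=-1.5\ldots\neq0.
\end{equation}

At $w=0$, $t=t_*$, the only critical point of $P$ is strictly preperiodic, so all cycles are repelling. The negative inverse branch of $P$ maps $[t,s]$ onto $[t,0]$. Its second iterate is increasing and has only attracting fixed points, hence exactly one. So all orbits of this branch converge exponentially fast to $-s$.

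\subsection{Model families}

Let $\bbD\subset\mathbb C$ be the disk of radius $3$ about $0$. All maps below are holomorphic in all variables and parameters, and real for real arguments.

\begin{defn}
A \emph{model family with $d=2$ and time $R$} assigns to each $(a_0,a_1)\in\bbD^2$ a H\'enon map $F=F_{a,b}$, with $b>0$ for real parameters, and maps $\Xi_j$ and $G_j(x,y)=(g_j(x,y),x)$ on $\bbD^2$, for $j\in\mathbb Z/2$. Let $b_*$ be the value of $b$ at $(0,0)$, and put
$$\Omega:=R|\log b_*|,\qquad\delta:=\exp(-\Omega^{1/3}).$$
We require the following.
\begin{enumerate}[i)]
\item $|g_j(x,y)-x^2-a_j|\leq\delta$.
\item $F^{R/2}\circ\Xi_j=\Xi_{j+1}\circ G_j$ where the right side is defined. The second coordinate of $\Xi_j$ is an affine function of $y$.
\item $b^R$ and $\det D\Xi_j$ do not vanish, and their logarithms oscillate by at most $\delta$, as functions of all variables and parameters.
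\end{enumerate}
The \emph{model family with $d=1$} is the H\'enon family itself, restricted to $|\log(b/b_*)|<1$. It has $R=1$, $\Xi_j=\Id$, $G_j=F$ and $a_0=a$, with $\Omega$ and $\delta$ as above.
\end{defn}

Asymptotic notation refers to $\Omega\to\infty$, and $O^*(\eta)$ means $O(\Omega^C\eta)$. By ii) and iii), where $G_j$ takes values in $\bbD^2$ we have
\begin{equation}\label{eq.jac}
-\partial_yg_j=(1+o(1))\theta_j,\qquad\text{where}\quad\prod_{j\bmod d}\theta_j=b^R
\end{equation}
and the $\theta_j$ do not depend on $(x,y)$.

\begin{prop}\label{swallow}
Every model family with $d=2$ and large $\Omega$ contains a model family with $d=2$ and time $2kR$, where $k\log\mu_*=(2+o(1))\Omega$. The same holds for the family with $d=1$, for a sequence of values $b_*\to0$. The new charts have the form $\Xi_1\circ\iota_j$.
\end{prop}

\begin{proof}
Let $k$ be an integer of the stated size. If $d=2$, let $\nu\in[\Omega^{-1/3},2\Omega^{-1/3}]$. If $d=1$, let $\nu=1$. These numbers are fixed in Step 3. We restrict to the parameters
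$$
\begin{array}{lll}
w=\nu+\zeta/k,\quad&t=t(w)+\eta/k\qquad&(d=2),\\
b=b_*e^\zeta,&t=t_*+\eta/k&(d=1),
\end{array}
$$
where $|\zeta|,|\eta|<1$. The letters $C_Z,C_E,C_D,C^{(i)}$ denote non-zero real constants that depend only on $d$.

\emph{Step 1: Reference orbits.} Put $m=dk$. For $i\in\mathbb Z/2$, define a backward orbit by $z^i_m=0$ and $(z^i_j)^2+a_j=z^i_{j+1}$ for $1\leq j<m$. The branches are specified by their signs at real parameters. The points $z^i_{dl}$, $0<l<k$, are negative, except that $z^i_{2d}$ and $z^0_{m-2d}$ are positive. If $d=2$, the points of odd index are positive.

The two orbits agree for $j>m-2d$, are opposite at $j=m-2d$, and have equal signs for smaller $j$. For $l\geq3$, the distance from $z^i_{dl}$ to $-s$ is exponentially small in $k-l$, and $z^i_d-\bar z$ is exponentially small in $k$. The points $z^i_j$, $d\leq j<m$, are bounded away from $0$ and have modulus less than $2$. If $d=2$, then $z^i_1=(w^2+z^i_2-t)^{1/2}=(1+o(1))\nu$, since $k\nu^2\to\infty$. Consequently, each of the products
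\begin{equation}\label{eq.prod}
\prod_{0<j<m}2z^i_j\qquad\text{and}\qquad\prod_{0<j<m-2d}(z^0_j+z^1_j),
\end{equation}
divided by $\nu(-\mu)^k$, converges to a non-zero real constant.

\emph{Step 2: Cross maps.} For $|u|,|u'|<\Omega^{-3}$, consider the system
$$
\xi_0=u,\qquad\xi_m=u',\qquad\xi_{j+1}=g_j(\xi_j,\xi_{j-1})\quad(0<j<m).
$$
Freeze the error terms $g_j-x^2-a_j$ and solve backward along $z^i$. The inverse branches contract exponentially, up to a factor $O(1/\nu)$, and the error terms are $O(\delta)$ in $C^1$. So the contraction principle gives a unique solution with $|\xi_j-z^i_j|=O((|u'|+\delta)/\nu)$. Write $X_i(u,u'):=\xi_1$ and $Y_i(u,u'):=\xi_{m-1}$.

Differentiate the recurrence. Induction from the left end and from the right end, respectively, gives
$$
\partial_{u'}\xi_{j+1}=2z^i_j\big(1+O(\Omega^{-2})\big)\partial_{u'}\xi_j,\qquad\partial_u\xi_j=O^*(\delta)\,\partial_u\xi_{j-1}.
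$$
Hence
\begin{equation}\label{eq.cross}
\partial_{u'}X_i=\frac{C^{(i)}+o(1)}{\nu(-\mu)^k},\qquad\partial_uX_i=O^*(\delta),\qquad\partial_uY_i=O(\delta^{k/2}).
\end{equation}
A solution of type $i+1$ from $u^-$ to $u$, followed by one of type $i$ from $u$ to $u^+$, forms an orbit exactly when
\begin{equation}\label{eq.glue}
X_i(u,u^+)=g_0(u,Y_{i+1}(u^-,u)).
\end{equation}

For small $e_0,e_1$, put
$$q_i(u):=g_0(u,Y_{i+1}(e_{i+1},u))-X_i(u,e_{i+1}).$$
By Cauchy's estimates, $q_i'(u)=2u+O^*(\delta)$. So the contraction principle determines $e_0,e_1=O^*(\delta)$ with $q_i'(e_i)=0$. Let $\varkappa_i:=q_i''(e_i)/2=1+o(1)$ and $D_i:=q_i(e_i)$. Then $D_0=a_0-z^0_1+O^*(\delta)$, and \eqref{eq.trans} gives
\begin{equation}\label{eq.D0}
k\nu D_0=C_D\eta+o(1).
\end{equation}

\emph{Step 3: The difference of the critical values.} Let $\Delta_j=\xi^0_j-\xi^1_j$ be the difference of two solutions of types $0$ and $1$. It satisfies
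$$
\Delta_{j+1}=(\xi^0_j+\xi^1_j+O(\delta))\Delta_j-(1+o(1))\theta_j\Delta_{j-1},
$$
and $\Delta_{m-2d}$ converges to a non-zero constant. If $\Delta_0=0$, then induction from the left and \eqref{eq.prod} give
$$\Delta_1=\frac{C_Z+o(1)}{\nu(-\mu)^k}.$$
If $\Delta_m=0$, then induction from the right gives $\Delta_j=(1+o(1))\theta_j\Delta_{j-1}/(2z^0_j)$ for $m-2d<j<m$. So $\theta_0\Delta_{m-1}=(C_E+o(1))b^{2R}$ by \eqref{eq.jac}. The first estimate applies to the terms $X_i$ in $q_i$, and the second to the terms $g_0$. Thus
\begin{equation}\label{eq.diff}
q_0(u)-q_1(u)=(C_E+o(1))\,b^{2R}-\frac{C_Z+o(1)}{\nu(-\mu)^k}.
\end{equation}
The same formula holds for $D_0-D_1$. Indeed, this number is the average over $\tau\in[0,1]$ of $q_0-q_1$ at the critical point of $\tau q_0+(1-\tau)q_1$.

We now arrange that
$$
C_E\,e^{-2\Omega}=\frac{C_Z}{\nu(-\mu)^k}\qquad\text{at }\zeta=\eta=0.
$$
The parity of $k$ takes care of the sign. For $d=1$, the equation then determines $b_*$ for each large $k$. For $d=2$, by \eqref{eq.mudot}, the function $k\log\mu+\log\nu$ varies by an amount of order $\Omega^{2/3}$ as $\nu$ runs through its range. It changes by $O(1)$ when $k$ changes by $2$. So suitable $k$ and $\nu$ exist.

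By \eqref{eq.D0} and \eqref{eq.diff}, the map
\begin{equation}\label{eq.param}
(\zeta,\eta)\mapsto\big(k\nu D_0,\ e^{2\Omega}(D_0-D_1)\big)
\end{equation}
converges to $(C_D\eta,\,C_E(e^{L_1}-e^{L_2}))$, where $L_1$ and $L_2$ are linear forms. The coefficient of $\zeta$ in $L_1-L_2$ is $2$ if $d=1$, and $\dot\mu/\mu_*$ if $d=2$. So the limit map is locally invertible at $0$.

\emph{Step 4: Rescaling.} Let $\sigma_i:=\partial_{u'}X_i(e_i,e_{i+1})$. Define
$$\ell_i:=\left(\frac{\sigma_i^2\sigma_{i+1}}{\varkappa_i^2\varkappa_{i+1}}\right)^{1/3},\qquad\text{so that}\quad\sigma_i\ell_{i+1}=\varkappa_i\ell_i^2.$$
Both $|\sigma_i|$ and $|\ell_i|$ are of order $e^{-2\Omega}$. Substitute $u=e_i+\ell_iU$ and $u^\pm=e_{i+1}+\ell_{i+1}U^\pm$ in \eqref{eq.glue}, with $|U|,|U^\pm|<20$. By \eqref{eq.cross} and Cauchy's estimates, it becomes
$$
U^+=U^2+a_i'+O^*(e^{-2\Omega}),\qquad\text{where }a_i':=D_i/(\varkappa_i\ell_i^2).
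$$
For prescribed $(a_0',a_1')\in\bbD^2$, the equations $D_i=\varkappa_i\ell_i^2a_i'$ ask for a zero of an $O(e^{-2\Omega})$-perturbation of \eqref{eq.param}. So they have a unique solution $(\zeta,\eta)=o(1)$. It is holomorphic in $(a_0',a_1')$, and varies by $O(e^{-2\Omega})$.

Take $(a_0',a_1')$ as the new parameters, and solve for $U^+=:g_i'(U,U^-)$ on $\bbD^2$. Here primes mark the new objects. Put
$$\iota_i(U,U^-):=(X_{i+1}(u^-,u),\,u^-).$$
Property ii) holds with time $2kR$ by construction. The new value $\Omega'$ is of order $\Omega^2$, so $O^*(e^{-2\Omega})$ is smaller than $\delta'$. This gives i).

For iii), note that $\det D\iota_i=\ell_0\ell_1\partial_{u'}X_{i+1}$. The logarithms of $b^R$, $\det D\Xi_1$, $\ell_i$ and $\partial_{u'}X_i$ oscillate by $O(1)$ on polydisks of radii at least $\Omega^{-3}$. They are now evaluated on sets of diameter $O(e^{-2\Omega})$, well inside those polydisks. By Cauchy's estimates, the new oscillations are $O^*(e^{-2\Omega})$.
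\end{proof}

\subsection{The proof of Theorem B ii)}

Start from the family with $d=1$ and a small $b_*$, and apply Proposition \ref{swallow} repeatedly. Each parameter domain maps into a compact subset of the previous one. So there is a compatible sequence of real parameters, which defines a H\'enon map $F=F_{a,b}$. Let $R_n$ be the time of the $n$th family. We have $\Omega_n=R_n|\log b|+O(1)$, and
$$
r_n=2k_n=\frac{4+o(1)}{\log\mu_*}\,\Omega_n\leq8|\log b|R_n.
$$
Also $k_n>2\Omega_n$, so $\Omega_n\leq R_n^2$ for $n\geq1$. At each step $\|D\iota_i\|\leq1$ and $|\det D\iota_i|\geq e^{-7k_n}$. Hence the charts of level $n$ satisfy
\begin{equation}\label{eq.xi}
\|D\Xi_j\|\leq1,\qquad|\det D\Xi_j|\geq e^{-7R_n}.
\end{equation}
In the rest of the proof, $C$ is an absolute constant.

\emph{The returns.} Let $\cB^0=[-1.6,1.6]\times[-2,2]$. At level $n\geq1$, the parameter $w$ is of order $\Omega_n^{-1/3}$, and $t$ is close to $-1.186$. Put $I=[t-w^2/2,\,1.2]$ and
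$$
\cB^n:=\Xi_1\big\{(\xi_1,\xi_0):\ w/2\leq\xi_1\leq2,\ |\xi_0|\leq2,\ \xi_2:=g_1(\xi_1,\xi_0)\in I\big\}.
$$
The map $\Xi_1$ is injective on real points, since it is triangular with non-vanishing Jacobian. So $(\xi_2,\xi_0)$ is a chart from $\cB^n$ onto $I\times[-2,2]$, and it preserves the horizontal foliation. We have $\xi_3=\xi_2^2+w+O(\delta)\in(w/2,2)$. Thus in this chart, $F^{R_n}$ is $(\xi_2,\xi_0)\mapsto(\xi_4,\xi_2)$, where $\xi_4=P(\xi_2)+O^*(\delta)$ in $C^2$.

The interval $P(I)$ lies in $I$ at distance $w^2/2$ from $\partial I$, and $P''\geq4w$. So this map is H\'enon-like. Let $\ell$ be the slope of the second coordinate of $\Xi_1$. Then $e^{-7R_n}\leq|\ell|\leq w$. In the chart $\Phi^n$, the second derivative of the return has modulus at least $3w/|\ell|$. So the return is $1$-quadratic.

On $\cB^{n+1}$, the coordinates of level $n$ satisfy $\xi_0=o(1)$ and $\xi_d=t+O(1/k_n)$. Hence $\cB^{n+1}\Subset\cB^n$. Along the orbit of a point of $\cB^{n+1}$, the number $\xi_{dl}$ is close to $0$ exactly when $k_n$ divides $l$. It has opposite signs for $l\equiv k_n-2$ and $l\equiv2k_n-2$ modulo $2k_n$. So the first $2k_n$ images of $\cB^{n+1}$ under $F^{R_n}$ are pairwise disjoint. By induction, $\cB^{n+1}$ is $R_{n+1}$-periodic.

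Finally, since $x_{R_n-1}$ is an affine function of $\xi_2$ with slope $\ell$, we have on $\cB^n$
\begin{equation}\label{eq.hprime}
\partial_xx_{R_n-1}=\ell^2\,\frac{2\xi_1+O(\delta)}{\det D\Xi_1},\qquad\text{so that}\quad|\partial_xx_{R_n-1}|\geq C^{-R_n}.
\end{equation}

\emph{Regularity.} We first show that for $p\in\cB^n$ and $1\leq l\leq R_n$,
\begin{equation}\label{eq.lower}
\|D_pF^l\|\geq C^{-l}\qquad\text{and}\qquad\|D_{F^{R_n-l}(p)}F^l\|\geq C^{-l}.
\end{equation}
Since the domains are nested, we may assume that $l\geq R_{n-1}$. For $l\geq R_n/2$, use \eqref{eq.hprime} and $\|DF\|\leq C$. Otherwise, round $l$ up to a multiple $l'\leq2l$ of $R_{n-1}$. The corresponding orbit segment lies within one solution from Step 2. There, in the charts of level $n-1$, the norm of a horizontal vector is multiplied by at least $\frac12\prod|2z_j^i|\geq\nu/C$. By \eqref{eq.xi}, this gives \eqref{eq.lower} for $l'$, and hence for $l$.

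We now use the convergence of most contracted directions, as in \cite{BC}. Let $M_l$, $1\leq l\leq R$, be successive products of $2\times2$ matrices with norm at most $C$ and determinant $b$, and suppose that $\|M_l\|\geq C^{-l}$. Let $v_l$ be a unit vector most contracted by $M_l$. Then $\|M_lv_l\|=b^l/\|M_l\|\leq(Cb)^l$, and every unit vector $v$ satisfies
\begin{equation}\label{eq.svd}
\|M_l\|\sin\measuredangle(v,v_l)\leq\|M_lv\|\leq\|M_l\|\sin\measuredangle(v,v_l)+(Cb)^l.
\end{equation}
Since $\|M_lv_{l+1}\|\leq Cb^{-1}\|M_{l+1}v_{l+1}\|$, it follows that $\measuredangle(v_l,v_{l'})\leq(Cb)^l$ for $l\leq l'$.

Apply this to $M_l=D_pF^l$ with $R=R_n$. We have $\|M_R|_{E^v}\|=b^R/\|\nabla x_{R-1}\|\leq(Cb)^R$. So $\measuredangle(E^v,v_l)\leq(Cb)^l$, and $\|M_l|_{E^v}\|\leq(Cb)^l$ for all $l$. For $l=1$, this shows that $E^v$ is within $Cb$ of the vertical direction.

Next apply it to $M_l=b^lD_qF^{-l}$ with $q=F^R(p)$. The norm of this matrix is the second norm in \eqref{eq.lower}. Since $\|M_1|_{E^h}\|=1$, the angle between $E^h$ and $v_1$ is at least $1/C$. The same then holds for every $v_l$, and \eqref{eq.svd} gives $\|M_l|_{E^h}\|\geq C^{-l}$.

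The opposite inequalities follow from $\|DF^{-1}\|\leq C/b$. Thus $\|DF^l|_{E^v_p}\|$ and $\|DF^{-l}|_{E^h_q}\|^{-1}$ lie between $(b/C)^l$ and $(Cb)^l$. As $\Jac F=b$, all the returns are $(2,C/|\log b|,b)$-regular.

\emph{Distortion.} On a full horizontal leaf of $\cB^n$, the coordinate $\xi_1$ runs from below $w$ to above $1$. By \eqref{eq.hprime}, $|\partial_xx_{R_n-1}|$ varies by a factor of at least $1/(2w)$. Apply Lemma \ref{deriv} with $\epsilon=C/|\log b|$. It shows that $\|DF^{R_n}(1,0)\|$ is within a factor $C$ of $|\partial_xx_{R_n-1}|$. Hence, for small $b$,
$$
\Dis(F^{R_n},\gamma^n)\geq\Omega_n^{1/3}/C\geq R_n^{1/3}.
$$
This completes the proof. \qed

\appendix

\section{Distortion Theorems for 1D Maps}\label{sec.app}

We need the real bounds with uniform constants, for finitely many renormalizations and for arbitrary restrictive intervals. The proof is a version of the classical smallest interval argument (\cite{Su}, \cite[Chapter VI]{MS}).

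For intervals $J\Subset U$, let $U_-$ and $U_+$ be the components of $U\setminus J$. The \emph{cross-ratio} is $|U||J|/(|U_-||U_+|)$. If $|U_\pm|\geq\tau|J|$, then $U$ contains the \emph{$\tau$-scaled neighborhood} of $J$. A diffeomorphism has \emph{defect} at most $V$ on an interval if it multiplies all cross-ratios there by at least $e^{-V}$. Defects add under composition. M\"obius maps, and $x^2$ on either half-line, have defect $0$. Any diffeomorphism $H$ has defect at most $2\Var_U\log|H'|$ on $U$.

\begin{thm}[Koebe Principle {\cite[Theorem IV.1.2]{MS}}]
Let $g$ be a $C^1$-diffeomorphism with defect at most $V$ on $U\supset J$. If $g(U)$ contains the $\tau$-scaled neighborhood of $g(J)$, then $\Dis(g,J)\leq K(V,\tau)$.
\end{thm}

\begin{thm}\label{real}
Let $H=H_*\circ\phi$, where $H_*$ is $A$-bounded and $\phi$ is $1$-small. Let $\Gamma_0\supset\ldots\supset\Gamma_k$ be restrictive intervals for $H$, with periods $1=P_0<\ldots<P_k$ and $|\Gamma_0|\leq2A$. Then the renormalization $g$ on $\Gamma_k$ is a diffeomorphism, and
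$$
\Dis(g,\Gamma_k)\leq K,\qquad|g(\Gamma_k)|\leq K\vartheta^k,
$$
where $K$ and $\vartheta<1$ depend only on $A$ and $\alpha$. If $k\geq k(A,\alpha)$, then $\Dis(g,\Gamma_k)$ is at most an absolute constant.
\end{thm}

\begin{proof}
Let $T=H^2$ and $V=\Var\log|H'|\leq1+2A^2/\alpha$. Consider a restrictive interval $\Gamma=[\ell_-,\ell]$ of period $P$. The \emph{pieces} $J_i:=T^i([0,\ell])$, $0\leq i<P$, are compact and disjoint. We write $\rho J$ for the open interval concentric with $J$ of length $\rho|J|$.

\emph{Step 1: Pullbacks.} Let $0<j\leq P$, and let $U_j\supset J_{j\bmod P}$ be an open interval that contains no other piece. For $i<j$, let $U_i$ be the component of $T^{-1}(U_{i+1})$ containing $J_i$. Then $0\notin U_i$ for $0<i<P$. Otherwise $U_i\supset J_0$, and so $U_j\supset J_{j-i}$. Thus $T:U_{i-1}\to U_i$ is a diffeomorphism for these $i$.

The interval $U_j$ meets at most three pieces, and hence so does each $U_i$. Therefore no point $z$ lies in more than six of $U_0,\ldots,U_{j-1}$. Indeed, if four of the corresponding pieces met the same half-line from $z$, then the interval around the farthest one would meet all four. So the total defect along the pullback is at most $12V$.

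\emph{Step 2: Space.} We claim that no piece lies in $(\ell,(1+\tau)\ell]$, for some $\tau=\tau(V)>0$. Suppose that $J_j$ does. If $2J_j$ contains another piece, then that piece is at most half as long, and we pass to it. This process ends with a piece $J_j\neq J_0$ such that $|J_j|\leq\tau\ell$, $2J_j\subset(0,(1+2\tau)\ell)$, and $2J_j$ contains no other piece.

Apply Step 1 with $U_j=2J_j$. By the Koebe Principle, $T^j$ has distortion at most $K=K(V)$ on the pullback $W\subset U_0$ of $\frac32J_j$. So $|DT^j|\leq K\tau$ on $W$, and $W\supset[0,(1+\frac1{4K})\ell)$. For $\tau=1/(10K)$, the map $T^j$ therefore contracts $[0,(1+2\tau)\ell]$ into itself. But consecutive points of the $T^j$-orbit of $0$ lie in different pieces, so this orbit cannot converge. The claim follows.

\emph{Step 3: Distortion.} Apply Step 1 with $U_P=(-\infty,(1+\tau)\ell)$. Each map $H\circ T^{P-1-i}$ sends $U_i\supset T^i(\Gamma)$ diffeomorphically onto $\{z:z^2<(1+\tau)\ell\}$. This interval contains the $\tau/5$-scaled neighborhood of
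$$S:=H\circ T^{P-1}(\Gamma)\subset[-\sqrt\ell,\sqrt\ell].$$
So these maps have distortion at most $K(V)$ on the pullbacks of the $\tau/10$-scaled neighborhood of $S$. This proves the first bound. It also shows that for $0<i<P$, the distance from $T^i(\Gamma)$ to $0$ is at least $|T^i(\Gamma)|/K$.

\emph{Step 4: Decay.} Let $\Gamma'=[\ell'_-,\ell']\subset\Gamma$ be restrictive of period $rP$, with $r\geq2$. Consider the intervals
$$E_l:=H\circ T^{lP-1}(\Gamma')\subset S,\qquad 1\leq l\leq r.$$
Note that $0\in S$. For $l<r$, Step 3 for $\Gamma'$ shows that the distance from $E_l$ to $0$ is at least $|E_l|/K$. For $l=r$ we have $E_r\subset[-\sqrt{\ell'},\sqrt{\ell'}]$, while by Step 2, $E_1$ contains a point of modulus at least $\sqrt{(1+\tau)\ell'}$. In all cases $|E_l|\leq(1-1/K)|S|$.

Pulling back with bounded distortion, we get $|T^{i+(l-1)P}(\Gamma')|\leq\vartheta|T^i(\Gamma)|$ for $0\leq i<P$, with $\vartheta=\vartheta(V)<1$. By induction, $|g(\Gamma_k)|$ and all the lengths $|T^i(\Gamma_k)|$ are at most $K\vartheta^k$.

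\emph{Step 5: The absolute bound.} We claim that for some $\eta=\eta(A,\alpha)>0$, the defects of $H$ add up to at most $13$ over any family of intervals of lengths at most $\eta$ and multiplicity at most six. The map $\phi$ contributes at most $12$. For $H_*$, consider the three exceptional points in the definition of $A$-boundedness, namely $c$ and the two ends. If $\eta\ll\rho$, the intervals that meet their $\rho$-neighborhood contribute at most $K\rho^\alpha$. On any other interval $W$, compare $H_*$ with a M\"obius map $\mathsf m$ that has the same nonlinearity at one point of $W$. The defect is at most
$$2\int_W|NH_*-N\mathsf m|\leq K(A,\alpha,\rho)\,\eta^\alpha|W|,$$
and it vanishes where $H_*$ is affine. Choosing first $\rho$ and then $\eta$ proves the claim.

Now let $\Gamma=\Gamma_k$ with $k$ large. In Step 2, the pullbacks of $\frac74J_j$ have lengths at most $K(V)|J_i|\leq\eta$, by the Koebe Principle and Step 4. So their total defect is at most $13$, and Step 2 holds with an absolute constant $\tau$. With this $\tau$, the pullbacks of the $\tau/10$-scaled neighborhood of $S$ in Step 3 have lengths at most $K(V)|T^i(\Gamma)|\leq\eta$. Their total defect is again at most $13$. The Koebe Principle now bounds $\Dis(g,\Gamma_k)$ by an absolute constant.
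\end{proof}

\end{document}
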